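# Tight Bounds for Oblivious Routing under Balance and Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the optimal competitive ratio of all-pairs oblivious routing in three models between undirected and directed graphs. For α-balanced digraphs it is $\tilde\Theta(\sqrt{\alpha n})$ for every $1\le\alpha\le n$. In particular, it is $\tilde\Theta(\sqrt n)$ for Eulerian digraphs. It is also $\tilde\Theta(\sqrt n)$ for symmetric demands in arbitrary digraphs and for undirected graphs with vertex capacities. The best previous upper bound in all three models was $O(n)$.

## 1. Introduction

Let $G=(V,E,c)$ be a simple digraph with $n$ vertices and positive capacities. A *demand* is a nonnegative matrix $D$ indexed by $V\times V$. It is *feasible* if some multicommodity flow routes it within the capacities. An *oblivious routing* fixes a unit flow $f_{st}$ for each pair in advance. It has *competitive ratio* $\rho$ if
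$$\sum_{s,t}D(s,t)f_{st}\le \rho\, c\qquad\text{for every feasible }D .$$
An optimal oblivious routing can be computed in polynomial time [2], so the question is how large the optimal ratio is. Tildes hide factors $\log^{O(1)}n$, with no dependence on the capacities.

### Previous results

The two extreme cases are understood. For undirected graphs with edge capacities the answer is $\Theta(\log n)$ (Räcke [10, 11]). For general digraphs it is $\Theta(n)$. Here the lower bound is due to Ene, Miller, Pachocki and Sidford [4], improving the $\Omega(\sqrt n)$ of Azar et al. [2]. The upper bound, $O(\sqrt k)$ for $k$ pairs, is due to Al-Najjar, Ben-Ameur and Leguay [1], improving Hajiaghayi, Kleinberg, Leighton and Räcke [5].

Three intermediate models have been studied.

* **Balanced digraphs.** A strongly connected digraph is *α-balanced* if $c(\delta^+S)\le\alpha\,c(\delta^-S)$ for every $S\subseteq V$. Ene et al. [4] introduced this notion to interpolate between the two extremes. They obtained ratio $O(\alpha\log^3n/\log\log n)$ for a *single source*. For all pairs they proved a lower bound of $\Omega(\sqrt n)$, already for $\alpha=1$.
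* **Symmetric demands**, meaning $D(s,t)=D(t,s)$, in arbitrary digraphs. The known lower bound is $\Omega(\sqrt n)$ [5].
* **Undirected graphs with vertex capacities.** The bounds of [5] are $\Omega(\sqrt n)$ and $O(\sqrt k\log n)$.

For all pairs we have $k=\Theta(n^2)$. To my knowledge, no $o(n)$ upper bound was known in any of these models.

| All-pairs model | Previous lower bound | Previous upper bound | This paper |
|---|---|---|---|
| Eulerian digraphs | $\Omega(\sqrt n)$ | $O(n)$ | $\tilde\Theta(\sqrt n)$ |
| α-balanced digraphs, $\alpha\le n$ | $\Omega(\sqrt n)$ | $O(n)$ | $\tilde\Theta(\sqrt{\alpha n})$ |
| Symmetric demands | $\Omega(\sqrt n)$ | $O(n)$ | $\tilde\Theta(\sqrt n)$ |
| Vertex capacities | $\Omega(\sqrt n)$ | $O(n)$ | $\tilde\Theta(\sqrt n)$ |

### New results

**Theorem 1.** In every α-balanced digraph, for every set of $q$ sources, there is an oblivious routing from these sources to all vertices with competitive ratio $\tilde O(\alpha+\sqrt{\alpha q})$.

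**Theorem 2.** In every digraph, for every set of $q$ terminals, there is an oblivious routing with competitive ratio $\tilde O(\sqrt q)$ for symmetric demands among the terminals. The same bound holds for arbitrary demands among $q$ terminals of an undirected graph with vertex capacities.

In the vertex-capacitated model, a path uses capacity at all its vertices, including its ends.

**Theorem 3.** For $1\le\alpha\le n$, there is an α-balanced digraph on at most $n$ vertices in which every oblivious routing has ratio $\Omega(\sqrt{\alpha n})$. More generally, for all $\alpha,q\ge1$, the bounds in Theorems 1 and 2 are tight up to the logarithmic factors.

### Ideas

For Theorem 1, we first embed in $G$ an Eulerian graph $H$ of shortcuts whose Laplacian dominates that of every feasible demand (Section 3). This makes random walks on $H$ into flows of low congestion (Section 4).

Mixing inside a cluster of a Räcke hierarchy may send flow around the entire digraph, so we can afford it only for a few large clusters. In a small cluster we run a random walk backwards from $t$ and let it be absorbed by capacity reserved for $s$. Stationarity of the walk shows that little flow escapes.

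For Theorem 2 (Section 6), each terminal chooses a hub. Pairs with the same two hubs and similar parameters can then use one another's routes. This reduces $q^2$ commodities to $\tilde O(q)$.

## 2. Preliminaries

We use the minimax theorem, the max-flow min-cut theorem, and four published results.

**(A)** [4, Theorem 2.3] A strongly connected digraph is α-balanced if and only if it has a circulation $w$ with $c\le w\le\alpha c$.

**(B)** [10] Every connected undirected graph with edge capacities $u$ has a laminar family with the following properties. It contains $V$ and all singletons, and each vertex lies in $O(\log n)$ members. Every demand that sends at most $u(\delta S)$ across each member $S$ can be routed with congestion $O(\log^3n)$.

**(C)** [7, §2.4] Let $\pi\ge 0$ be vertex weights in a digraph. If $c(\delta^+A)\ge\pi(A)\pi(V\setminus A)/\pi(V)$ for every $A$, then the demand $\pi(u)\pi(v)/\pi(V)$ can be routed with congestion $O(\log n)$.

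**(D)** [1] Any $k$ pairs in a digraph have an oblivious routing with ratio $O(\sqrt k)$.

If $\alpha>n$, then Theorem 1 follows from (D), since $k\le qn$. We therefore assume $\alpha\le n$.

**Lemma 4.** It suffices to prove Theorem 1, and the digraph case of Theorem 2, for strongly connected graphs on at most $n$ vertices with capacities in $[1,N]$, where $N=n^{O(1)}$. In Theorem 1 we may also assume that $w$ takes values in $[1,N]$.

*Proof.* We split the pairs into classes $i\in\mathbb Z$ and construct capacities $c_i$ with three properties:

* The nonzero values of $c_i$ are within a polynomial factor of each other.
* $\sum_ic_i\le O(\log n)\,c$.
* The class-$i$ part of any feasible demand has congestion $O(1)$ in $c_i$.

We then route class $i$ in the strong components of $c_i$, losing a factor $O(\log n)$ overall.

*Balanced graphs.* Write $w=\sum_j a_j1_{C_j}$ using at most $n^2$ directed cycles. The class of $(s,t)$ is the largest $i$ such that $s$ reaches $t$ using cycles with $a_j\ge2^i$. Such a pair is separated by a cut of capacity at most $n^32^{i+1}$. So a feasible class-$i$ demand has total value at most $F=n^52^{i+1}$. Put
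$$\tau=2^i/(2n^5),\qquad w_i=\sum_{j:\,a_j\ge\tau}\min(a_j,nF)\,1_{C_j},\qquad c_i=w_i\,c/w .$$
Then $w_i$ is a circulation with $c_i\le w_i\le\alpha c_i$, and the first property holds for both $c_i$ and $w_i$. Cycle $j$ has total coefficient $O(a_j\log n)$ over all $i$, which gives the second.

For the third, route the demand on simple paths, with load at most $\min(c,F)$. An edge with $w(e)\ge2n^2\tau$ has $c_i(e)\ge F$ if it lies on a cycle with $a_j\ge nF$, and has $c_i(e)\ge c(e)/2$ otherwise. The paths using any other edge have total value at most $2n^4\tau=2^i/n$. Reroute them along cycles with $a_j\ge2^i$, where $c_i\ge2^i/n$. The resulting congestion is at most 3.

*Symmetric demands.* Only pairs within a strong component matter. The class of a pair is the largest $i$ such that its ends are strongly connected by edges with $c\ge2^i$. A feasible symmetric class-$i$ demand has total value at most $F=n^42^{i+1}$. Let $c_i=\min(c,F)$ on edges with $c\ge2^i/n^2$, and delete the other edges. The first two properties are immediate. Paths using deleted edges have total value at most $2^i$, and we reroute them on edges with $c\ge2^i$. The congestion is at most 2. ∎

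## 3. Spectral shortcuts in Eulerian digraphs

In Sections 3–5, $G$ and $w$ are as in Lemma 4. Write $w(S)=w(\delta^+S)=w(\delta^-S)$. This is at least 1 for $\emptyset\ne S\ne V$.

Apply (B) to $w$ with directions ignored. Call the members of the laminar family *clusters*. Each vertex lies in at most $h=O(\log n)$ clusters. A demand $M$ is *$a$-light* if
$$M(S,V\setminus S)+M(V\setminus S,S)\le a\,w(S)\qquad\text{for every cluster }S .$$
By (B), an $a$-light demand sends at most $aQ\,w(U)$ across every set $U$, where $Q=O(\log^3n)$. For $f\in\mathbb R^V$, put
$$\mathcal E_M(f)=\sum_{u,v}M(u,v)\,(f(u)-f(v))^2 .$$

Let $\mathcal H$ be the set of demands with zero diagonal that are Eulerian (equal row and column sums at each vertex) and can be routed within the directed capacities $w$. This set is compact and convex.

**Lemma 5 (shortcuts).** There is $H\in\mathcal H$ such that $\mathcal E_M(f)\le\beta\,\mathcal E_H(f)$ for every 1-light $M$ and every $f$, where $\beta=O(\log^7n)$.

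We first attach a probability measure $\mu_C$ to each cluster $C$. For a singleton it is the point mass. Otherwise, summing over the children $S$ of $C$, let
$$m_C=\sum_Sw(S)\ge w(C),\qquad \mu_C=\frac1{m_C}\sum_Sw(S)\mu_S .$$
By induction on $C$,
$$m_C\,\mu_C(S)\le w(S)\qquad\text{for every cluster }S\subsetneq C. \tag{1}$$

*Proof of Lemma 5.* **Step 1: one demand dominates all light demands.** Let $S^\uparrow$ denote the parent of $S$, and set
$$K=\sum_{S\ne V}w(S)\,\mu_S\otimes\mu_{S^\uparrow}=\sum_{|C|\ge2}m_C\,\mu_C\otimes\mu_C .$$
By (1), $K$ is $2h$-light. Its total mass $|K|$ is at most $hn^2N$.

The difference $f(u)-f(v)$ telescopes into at most $2h$ terms $\pm\langle\mu_S-\mu_{S^\uparrow},f\rangle$, one for each cluster $S$ separating $u$ from $v$. By Cauchy–Schwarz and Jensen's inequality, every 1-light $M$ satisfies
$$\mathcal E_M(f)\le2h\sum_{S\ne V}w(S)\langle\mu_S-\mu_{S^\uparrow},f\rangle^2\le2h\,\mathcal E_K(f). \tag{2}$$

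**Step 2: one function at a time.** We show that for each nonconstant $f$ there is $H_f\in\mathcal H$ with
$$\mathcal E_K(f)\le O(hQ\log n)\,\mathcal E_{H_f}(f). \tag{3}$$

Scale $f$ so that $\max f-\min f=1$. A single unit demand is 1-light, so (2) gives $\mathcal E_K(f)\ge1/(2h)$. Hence the pairs with $(f(u)-f(v))^2\le1/(4h|K|)$ contribute at most half of $\mathcal E_K(f)$. The other differences fall into $O(\log n)$ dyadic ranges. So for some $\eta>0$, the $K$-mass $k$ of the pairs with difference in $[2\eta,4\eta)$ satisfies $k\eta^2\ge\mathcal E_K(f)/O(\log n)$.

For $j\in\mathbb Z$, let $k_j$ be the $K$-mass of the pairs with one end in $\{f\le j\eta\}$ and the other in $\{f\ge(j+1)\eta\}$. Then $\sum_jk_j\ge k$. Every set $U$ separating these two sets has $w(U)\ge k_j/(2hQ)$. So there is a directed flow of that value from the first set to the second, within the capacities $w$. We may take it to consist of simple paths whose interior vertices satisfy $j\eta<f<(j+1)\eta$.

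Consider these paths for all $j$ together.

* An edge $uv$ is a one-edge path for at most $\lfloor|f(u)-f(v)|/\eta\rfloor\le (f(u)-f(v))^2/\eta^2$ values of $j$. So the one-edge paths have total value at most $\mathcal E_w(f)/\eta^2$.
* Every edge of a longer path has an end with $j\eta<f<(j+1)\eta$. So an edge lies on longer paths for at most two values of $j$, and after halving, all longer paths fit within $w$ simultaneously. Subtract each halved path from $w$ and replace it by a direct edge between its ends. This gives $H'\in\mathcal H$. The longer paths have total value at most $2\mathcal E_{H'}(f)/\eta^2$.

Thus $\mathcal E_w(f)+2\mathcal E_{H'}(f)\ge k\eta^2/(2hQ)$. One of $w,H'\in\mathcal H$ therefore satisfies (3).

**Step 3: all functions at once.** We use a random projection, as in the cut-matching game [6]. Let $f\perp\mathbf 1$ be any centered Gaussian vector with $\mathbb E\,\mathcal E_K(f)=1$. Let $\zeta$ be the maximum of $(f(u)-f(v))^2/\mathbb E(f(u)-f(v))^2$ over the pairs with nonzero denominator. Then $\mathbb E\zeta=O(\log n)$, and for every outcome,
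$$\mathcal E_{H_f}(f)\le\zeta\cdot\max_{H\in\mathcal H}\mathbb E\,\mathcal E_H(f).$$
Taking expectations in (3) gives $\max_H\mathbb E\,\mathcal E_H(f)\ge1/O(hQ\log^2n)$.

The quantity $\mathbb E\,\mathcal E_H(f)$ is bilinear in $H$ and the covariance of $f$. The admissible covariances form a compact convex set, since $\mathcal E_K$ is positive definite on $\mathbf 1^\perp$ by (2). By minimax, a single $H$ satisfies the bound for every covariance. Rank-one covariances give $\mathcal E_K\le O(hQ\log^2n)\,\mathcal E_H$. Combining this with (2) proves the lemma. ∎

Fix this $H$ and regard it as a capacitated digraph. It is Eulerian and $\mathcal E_H$ vanishes only on constants, so it is strongly connected. Since it is routable within $w$,
$$H(\delta^+S)=H(\delta^-S)\le w(S)\qquad\text{for all } S. \tag{4}$$
Fix a routing of $H$ within $w$. It maps flows in $H$ linearly to flows in $G$, and a load of at most $aH$ becomes a load of at most $a\alpha c$.

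## 4. Random-walk flows

Define the operator $L$ and its transpose by
$$(Lx)(u)=\sum_vH(v,u)(x(u)-x(v)),\qquad (L^{\mathsf T}x)(u)=\sum_vH(u,v)(x(u)-x(v)).$$
For $x\ge0$, the flow $H(u,v)x(u)$ has net outflow $Lx$, and the flow $H(u,v)x(v)$ has net inflow $L^{\mathsf T}x$.

Let $\Lambda$ denote either operator. We use two standard consequences of the maximum principle for a strongly connected Eulerian graph.

* The kernel of $\Lambda$ consists of the constants, and its image is $\mathbf 1^\perp$.
* Let $U\ne V$ and $b\ge0$. The system $(\Lambda+\operatorname{diag}b)x=d$ on $U$, with $x=0$ off $U$, has a unique solution. The solution operator is entrywise nonnegative and is nonincreasing in $b$.

The next lemma is a discrete De Giorgi–Stampacchia truncation argument.

**Lemma 6.** There is $B=O(\log^8n)$, with $B\ge1$, such that the following holds. Let $x\in\mathbb R^V$ and suppose $Z=\{x\le0\}$ is nonempty. If some $a$-light $M$ satisfies $(\Lambda x)(u)\le M(u,Z)$ for all $u\notin Z$, then $x\le aB$.

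*Proof.* Scale so that $a=1$. Keep only the entries of $M$ in $(V\setminus Z)\times Z$, and add demand $1/n$ from each $u\notin Z$ to a fixed vertex of $Z$. Now $M$ is 2-light, and $d(u)=M(u,Z)$ lies in $[1/n,2nN]$ for $u\notin Z$.

For $\theta\ge0$, let $\sigma(\theta)=d(\{x>\theta\})$. Put $\Delta=8\beta$ and $\varphi(y)=\min\{(y-\theta)_+,\Delta\}$. Let $\Phi$ be a primitive of $\varphi$. Since $0\le\varphi'\le1$,
$$\varphi(y)(y-z)-\Phi(y)+\Phi(z)=\int_z^y(\varphi(y)-\varphi(r))\,dr\ge\tfrac12(\varphi(y)-\varphi(z))^2 .$$
Apply this to the values of $x$ at the two ends of each edge, and sum with weights $H$. The $\Phi$ terms cancel because $H$ is Eulerian. For $f=\varphi\circ x$ we obtain $\mathcal E_H(f)\le2\langle f,\Lambda x\rangle$. As $f$ vanishes on $Z$,
$$\Delta^2\sigma(\theta+\Delta)\le\mathcal E_M(f)\le2\beta\,\mathcal E_H(f)\le4\beta\langle f,\Lambda x\rangle\le4\beta\Delta\,\sigma(\theta).$$
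So $\sigma(\theta+\Delta)\le\sigma(\theta)/2$. We have $\sigma(0)\le2n^2N$, and nonzero values of $\sigma$ are at least $1/n$. Hence $\sigma$ vanishes after $O(\log n)$ steps. ∎

### Routing through a hub

**Lemma 7.** For each cluster $C$ with $|C|\ge2$, there are unit flows $g_{st}$ in $H$, for $s,t\in C$, with the following property. Suppose $D$ is supported on $C\times C$ and satisfies $D(S,V),\,D(V,S)\le a\,w(S)$ for all clusters $S\subsetneq C$. Then
$$\sum_{s,t}D(s,t)g_{st}\le30aB\cdot H .$$

These flows may leave $C$.

*Proof.* Write $\mu=\mu_C$ and $m=m_C$. Call a measure $d$ on $C$ *$a$-bounded* if $d(S)\le a\,w(S)$ for all clusters $S\subsetneq C$. Its total mass is then at most $am$. By (1), $m\mu$ is 1-bounded. We will use the following fact three times.

> (∗) If $d$ is $a$-bounded, $\Lambda x\le d$ on $\{x>0\}$, and $\mu\{x\le0\}\ge\frac12$, then $x\le3aB$.

To see this, let $M$ be the product of $d$ with $\mu$ conditioned on $\{x\le0\}$. Across a cluster $S\subsetneq C$ it sends at most $d(S)+2am\,\mu(S)\le3a\,w(S)$. Across any other cluster it sends nothing. So Lemma 6 applies.

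For $s\in C$, let $y_s$ solve $Ly_s=1_s-\mu$ with $\min y_s=0$. These are the exit frequencies of Lovász and Winkler [8]. We claim that
$$\langle\mu,y_s\rangle\le6B/m. \tag{5}$$
Let $\theta$ be a $\mu$-median of $y_s$. Applying (∗) to $m(\theta-y_s)$ with $d=m\mu$ gives $\theta\le3B/m$.

Next let $U=\{y_s>\theta\}$ and $z=(y_s-\theta)_+$. On $U$ we have $Lz\le Ly_s\le1_s$. Let $p\ge0$ solve $L^{\mathsf T}p=m\mu$ on $U$ and vanish off $U$. By (∗), $p\le3B$. Therefore
$$m\langle\mu,z\rangle=\langle L^{\mathsf T}p,z\rangle=\langle p,Lz\rangle\le p(s)\le3B .$$
Since $y_s\le\theta+z$, this proves (5).

Now let $d(s)=D(s,V)$ and $Y=\sum_sd(s)y_s$. Then $LY\le d$, and (5) gives $\langle\mu,Y\rangle\le6aB$. By Markov's inequality, (∗) applies to $Y-12aB$. Hence $Y\le15aB$.

Define $y'_t$ in the same way using $L^{\mathsf T}$. The same argument gives $\sum_tD(V,t)y'_t\le15aB$. Finally, put $g_{st}(u,v)=H(u,v)(y_s(u)+y'_t(v))$. Its net outflow is $1_s-1_t$, and the load bound follows. ∎

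### Absorption inside a cluster

Let $\Pi$ be the set of pairs $(s,t)$ with $s$ a source and $t\ne s$. Fix $R\ge1$. Let $G[C]\sqcup H[C]$ be the multigraph on $C$ containing the edges of both induced subgraphs.

**Lemma 8.** Let $C\ne V$ be a cluster containing at most $R$ sources. For $(s,t)\in\Pi\cap C^2$ there are $s$–$t$ flows $\phi_{st}$ in $G[C]\sqcup H[C]$, of values $|\phi_{st}|\le1$, such that every $D$ supported on $\Pi\cap C^2$ satisfies:

1. If $D(V,S)\le a\,w(S)$ for all clusters $S\subseteq C$, then $\sum D(s,t)\phi_{st}$ is at most $aBR\,c$ on $G[C]$ and at most $aB\,H$ on $H[C]$.
2. If $D$ is feasible in $G$, then $\sum D(s,t)(1-|\phi_{st}|)\le2w(C)$.

*Proof.* First fix a demand $\bar D$ on $\Pi\cap C^2$ that is feasible *inside* $G[C]$. Let it be routed by flows $\bar f_{sv}$ of value $\bar D(s,v)$. We construct a family that satisfies (1) for every $D$, and also satisfies
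$$\sum\bar D(s,t)(1-|\phi_{st}|)\le w(C). \tag{6}$$

*Construction.* Put $b_s(v)=R\,\bar D(s,v)$. Let $p_{st}\ge0$ vanish off $C$ and solve
$$(L^{\mathsf T}+\operatorname{diag}b_s)\,p_{st}=1_t\quad\text{on }C .$$
The flow $H(u,v)p_{st}(v)$ delivers one unit to $t$. It draws $b_s(v)p_{st}(v)$ from each $v\in C$. The remainder,
$$\varepsilon_{st}=\sum_{u\notin C,\ v\in C}H(u,v)p_{st}(v),$$
comes from outside $C$. Supply each $v\in C$ from $s$ by the flow $R\,p_{st}(v)\bar f_{sv}$. Decompose the combined flow into paths and cycles, and keep only the paths starting at $s$. Every edge used has its head in $C$, so this gives a flow $\phi_{st}$ inside $C$ of value $1-\varepsilon_{st}$.

*Escaping flow.* The function $P_s=\sum_tb_s(t)p_{st}$ solves $(L^{\mathsf T}+\operatorname{diag}b_s)P_s=b_s$ on $C$. Also $(L^{\mathsf T}+\operatorname{diag}b_s)1_C\ge b_s$ on $C$. Hence $P_s\le1$, and (4) gives
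$$R\sum_t\bar D(s,t)\varepsilon_{st}=\sum_{u\notin C,\ v\in C}H(u,v)P_s(v)\le w(C).$$
Summing over the at most $R$ sources in $C$ proves (6).

*Load.* Let $D$ be as in statement 1, and put $d(t)=D(V,t)$. Let $x$ solve $L^{\mathsf T}x=d$ on $C$ and vanish off $C$. By monotonicity in $b_s$,
$$\sum_{s,t}D(s,t)p_{st}\le x .$$
Let $\nu$ be the distribution of the head of an edge of $\delta^+C$ chosen with probability proportional to $w$. The demand $d\otimes\nu$ is $a$-light. For clusters $S\subseteq C$ this is the hypothesis. For any other cluster $S$, use $d(C)\le a\,w(C)$: the demand crossing $S$ is at most $a$ times the $w$-weight of the edges of $\delta^+C$ that cross $S$, and these all cross in the same direction.

So $x\le aB$ by Lemma 6. This bounds the load on $H[C]$. The load on $G[C]$ is at most
$$R\sum_{s,v}\bar f_{sv}\sum_tD(s,t)p_{st}(v)\le aBR\,c .$$

*Removing the dependence on $\bar D$.* The families satisfying statement 1 form a compact convex set. The left side of (6) is affine in the family and linear in $\bar D$. By minimax, one such family satisfies (6) for every $\bar D$ feasible in $G[C]$.

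Finally, let $D$ be feasible in $G$. In a routing of $D$, the paths that leave $C$ have total value at most $c(\delta^+C)\le w(C)$. The remaining paths route a demand feasible in $G[C]$. Together with (6), this proves statement 2. ∎

## 5. Proof of Theorem 1

Set $R=\sqrt{\alpha q}$. Call a cluster *small* if it is not $V$ and contains at most $R$ sources. Call it *large* otherwise. There are at most $1+hq/R$ large clusters.

Process the non-singleton clusters from the bottom up. At cluster $C$, let $\Pi_C$ be the set of pairs in $\Pi\cap C^2$ that have no route yet. Let $g_{st}$ and, for small $C$, $\phi_{st}$ be the flows of Lemmas 7 and 8.

* **If $C$ is large,** route every pair in $\Pi_C$ by $g_{st}$.
* **If $C$ is small,** treat each pair in $\Pi_C$ as follows.
  * (a) If $g_{st}(\delta^+C)\le\frac12$, route it by a unit flow inside $H[C]$ that is at most $2g_{st}$. Such a flow exists by path decomposition.
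  * (b) Otherwise, if $|\phi_{st}|\ge\frac12$, route it by $\phi_{st}/|\phi_{st}|$.
  * (c) Otherwise, leave it without a route.

Since $V$ is large, every pair eventually gets a route. Mapping the edges of $H$ into $G$ gives an oblivious routing in $G$.

Fix a feasible demand $D$. By statement 2 of Lemma 8, the pairs left without a route at a small cluster $S$ have total demand at most $4w(S)$. A large cluster leaves none. Also, the demand entering any set $S$, and the demand leaving it, are each at most $w(S)$. So for every $C$, the restriction of $D$ to $\Pi_C$ satisfies the hypothesis of Lemma 7 with $a=5$. Thus
$$\sum_{(s,t)\in\Pi_C}D(s,t)g_{st}\le150B\cdot H. \tag{7}$$

Each large cluster therefore contributes load at most $150B\cdot H$.

For a small cluster, step (a) contributes at most $300B\cdot H$, all inside $C$. Evaluate (7) on $\delta^+C$ and use (4). This shows that the pairs failing the test in (a) have total demand at most $300B\,w(C)$. These pairs thus satisfy the hypothesis in statement 1 of Lemma 8 with $a=300B$. So step (b) contributes at most $600B^2H$ on $H[C]$ and at most $600B^2R\,c$ on $G[C]$.

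An edge of $G$ or $H$ lies inside at most $h$ clusters. The total congestion in $G$ is therefore at most
$$\alpha\Big[150B\Big(1+\frac{hq}R\Big)+h(300B+600B^2)\Big]+600hB^2R=O\big(hB^2(\alpha+\sqrt{\alpha q})\big).$$
Together with Lemma 4, this proves Theorem 1. ∎

## 6. Proof of Theorem 2

Let $G$ be strongly connected with capacities in $[1,N]$. Order the terminals, and index symmetric demands by the pairs $(s,t)$ with $s<t$. Let $\mathcal D$ be the polytope of feasible symmetric demands.

A unit *two-way flow* between two probability measures on $V$ consists of a unit flow in each direction. Two-way flows can be concatenated and averaged. We must choose one for each pair.

### Hubs and ports

We use a directed expander hierarchy, built by the minimal-separator idea of Pătraşcu and Thorup [9]. Start with $C=V$. Let $X_C$ be a minimum-capacity edge set such that every strong component of $G[C]-X_C$ has at most $|C|/2$ vertices. Recurse on the components with at least two vertices. In this section, the sets $C$ obtained this way are the *clusters*. Each vertex lies in at most $h=O(\log n)$ of them.

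Let $\pi_C(v)$ be the capacity of the edges of $X_C$ with tail $v$, and let $\mu_C=\pi_C/\pi_C(C)$.

Take $A\subset C$ with $|A|\le|C|/2$. Remove from $X_C$ all edges touching $A$, and add all edges from $A$ to $C\setminus A$. The result is again a valid choice for $X_C$. The same holds if we instead add all edges from $C\setminus A$ to $A$. By minimality, both directed cuts have capacity at least $\pi_C(A)$. So by (C), the demand $\pi_C\otimes\mu_C$ is routable in $G[C]$ with congestion $O(\log n)$.

If $C$ is the smallest cluster containing $s$ and $t$, the pair $(s,t)$ has the two *ports* $(s,C)$ and $(t,C)$. There are at most $qh$ ports. Write $D(p)$ for the total demand of the pairs having port $p$. The *hubs* of a port $(s,C)$ are the clusters $Z\supseteq C$.

**Lemma 9.** Let $D\in\mathcal D$. For each port $p=(s,C)$ we can split $D(p)$ among its hubs $Z$, and route each share as a two-way flow between $s$ and $\mu_Z$, with total congestion at most $\gamma=O(\log^2n)$.

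*Proof.* A routing of $D$ is a weighted collection of closed walks, each passing through the two ends $s,t$ of its pair. Let $Z$ be the smallest cluster containing such a walk. It is a hub of both ports. By minimality of $Z$, the walk uses an edge of $X_Z$. Let $v$ be the tail of that edge. The walk gives two-way flows between $s$ and $v$ and between $t$ and $v$. Over all walks, these have congestion at most 2.

For a given $Z$, the amount arriving at $v$ is at most $2\pi_Z(v)$. The routing of $\pi_Z\otimes\mu_Z$ connects these amounts to $\mu_Z$ in both directions, with congestion $O(\log n)$ inside $Z$. Each edge lies inside at most $h$ clusters. ∎

### A routing for a given reference demand

Set $R=\sqrt q$ and fix $\bar D\in\mathcal D$. Below, each commodity either uses capacity reserved according to $\bar D$ or uses its own maximum flow. This dichotomy is in the spirit of the $O(\sqrt k)$ bounds of [1, 3]. The new point is to apply it to only $\tilde O(q)$ commodities.

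**Ports.** Let $\kappa_p=\max_{D\in\mathcal D}D(p)$, which lies in $[\frac12,nN]$. Call $p$ *reserved* if $R\bar D(p)\ge\kappa_p$.

Apply Lemma 9 once to $\bar D$, and use that solution for all reserved ports. For an unreserved port, apply it to a demand attaining $\kappa_p$. In both cases let $z(p)$ be the hub receiving the largest share of $p$, and let $g_p$ be the corresponding two-way flow scaled to unit value. Then
$$\sum_{p\text{ reserved}}\bar D(p)\,g_p\le h\gamma\,c,\qquad \kappa_p\,g_p\le h\gamma\,c\quad\text{for each unreserved }p. \tag{8}$$

The *type* of $p$ records $z(p)$, the integer $\lfloor\log_2\kappa_p\rfloor$, and whether $p$ is reserved. The integer takes at most $J=O(\log n)$ values.

**Groups.** Put two pairs in the same *group* if their first ports have the same type and their second ports have the same type. Both hubs of a pair contain both of its terminals. So there are at most $4qh^2J^2$ groups, and each port occurs in at most $4hJ$ groups.

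For a group $\Gamma$, let $\kappa_\Gamma=\max_{D\in\mathcal D}D(\Gamma)$. Call $\Gamma$ *reserved* if $R\bar D(\Gamma)\ge\kappa_\Gamma$. Define a probability distribution $\nu_\Gamma$ on its pairs:

* If $\Gamma$ is reserved, $\nu_\Gamma$ is proportional to $\bar D$ on $\Gamma$.
* Otherwise, choose $\nu_\Gamma$ so that $\kappa_\Gamma\nu_\Gamma\in\mathcal D$.

There are then routings $f_\Gamma$ of the symmetric demands $\nu_\Gamma$ with
$$\sum_{\Gamma\text{ reserved}}\bar D(\Gamma)f_\Gamma\le c,\qquad \kappa_\Gamma f_\Gamma\le c\quad\text{for each unreserved }\Gamma. \tag{9}$$

**Routes.** Let $(s,t)\in\Gamma$, and let $Z,Z'$ be the two hubs of $\Gamma$. Draw $(s',t')$ from $\nu_\Gamma$, and use the average of the two-way flows
$$s\ \leftrightarrow\ \mu_Z\ \leftrightarrow\ s'\ \leftrightarrow\ t'\ \leftrightarrow\ \mu_{Z'}\ \leftrightarrow\ t .$$
The middle link is taken from $f_\Gamma$. The other four links are the flows $g_p$ of the ports of $(s,t)$ and $(s',t')$.

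### Analysis

Let $D\in\mathcal D$ and put $D'=\sum_\Gamma D(\Gamma)\nu_\Gamma$. The load is
$$\sum_\Gamma D(\Gamma)f_\Gamma+\sum_p\big(D(p)+D'(p)\big)g_p .$$
Define the linear functional
$$y(D)=\sum_{p\text{ unreserved}}\frac{D(p)}{\kappa_p}+\sum_{\Gamma\text{ unreserved}}\frac{D(\Gamma)}{\kappa_\Gamma}.$$
We bound the load in three parts.

1. *The flows $f_\Gamma$.* A reserved group has $D(\Gamma)\le\kappa_\Gamma\le R\bar D(\Gamma)$. By (9), these flows contribute congestion at most $R+y(D)$.

2. *Reserved ports.* Here $D(p)\le\kappa_p\le R\bar D(p)$. Each group also adds at most $R\bar D(p)$ to $D'(p)$. Indeed, a reserved group has $D(\Gamma)\nu_\Gamma\le R\bar D$. An unreserved group has $D(\Gamma)\nu_\Gamma\in\mathcal D$, so it adds at most $\kappa_p$. By (8), reserved ports contribute at most $(1+4hJ)h\gamma R$.

3. *Unreserved ports.* For a pair, consider the sum of $1/\kappa_p$ over its unreserved ports. Within a group this sum is constant up to a factor of 2. Since $D$ and $D'$ have the same total on each group,
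$$\sum_{p\text{ unreserved}}\frac{D'(p)}{\kappa_p}\le2\sum_{p\text{ unreserved}}\frac{D(p)}{\kappa_p}.$$
By (8), unreserved ports contribute at most $3h\gamma\,y(D)$.

So the congestion is $\tilde O(R+y(D))$ for *every* $D\in\mathcal D$. On the reference demand itself, each term of $y$ is less than $1/R$. Hence
$$y(\bar D)\le(qh+4qh^2J^2)/R=\tilde O(\sqrt q).$$

As $\bar D$ varies, only finitely many functionals $y$ arise. Keep one routing for each. By minimax, some convex combination of these functionals is $\tilde O(\sqrt q)$ on all of $\mathcal D$. The same convex combination of the routings has competitive ratio $\tilde O(\sqrt q)$.

### Vertex capacities

Replace each vertex $v$ by an edge $v^-v^+$ of capacity $c(v)$. Replace each undirected edge $uv$ by edges $u^+v^-$ and $v^+u^-$ of sufficiently large capacity. Represent a terminal $v$ by $v^-$. A feasible demand becomes a symmetric demand of congestion at most 2.

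Take a routing of ratio $\rho$ for symmetric demands in this digraph, and route $\{s,t\}$ along the flow from $s^-$ to $t^-$. The load at $v$ is at most the load on $v^-v^+$ plus the demand ending at $v$. The latter is at most $c(v)$. So the ratio is at most $2\rho+1$. This proves Theorem 2. ∎

## 7. Lower bounds

### Proof of Theorem 3

**A layered cycle.** This construction interpolates between the two examples of [4]. Let $\alpha,\ell\ge1$ be integers and put $k=\alpha\ell$. Take layers $V_0,\dots,V_\ell$ of $k$ vertices each. Include all *forward* edges from $V_{i-1}$ to $V_i$, with capacity 1. Include all *return* edges from $V_\ell$ to $V_0$, with capacity $1/\alpha$. Weight 1 on every edge is a circulation, so the graph is α-balanced by (A).

Let $uv$ be a forward edge. We can send $k$ units from $u$ to $v$ with congestion at most 2: spread them over the layer of $v$, send them uniformly around the cycle, and collect them at $v$. So a routing of ratio $\rho$ puts at most $2\rho/k$ of $f_{uv}$ on the edge $uv$. Every other $u$–$v$ path uses a return edge.

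Now place unit demand on all $\ell k^2$ forward edges. This is feasible. The return edges have total capacity $k^2/\alpha$, so
$$\ell k^2(1-2\rho/k)\le\rho k^2/\alpha,\qquad\text{that is,}\qquad\rho\ge k/3 .$$

Given $n\ge2$ and $1\le\alpha\le n$, replace $\alpha$ by $\lfloor\min(\alpha,n/2)\rfloor$ and take $\ell=\lfloor\sqrt{n/(2\alpha)}\rfloor$. The graph has at most $2\alpha\ell^2\le n$ vertices, and $\rho=\Omega(\sqrt{\alpha n})$. Taking $n=q$ shows that Theorem 1 is tight when $\alpha\le q$.

**The remaining cases** follow from the example of Azar et al. [2], as in [5]. Take a source $s$, vertices $u_1,\dots,u_k$, and a sink $t_{ij}$ for each unordered pair $\{i,j\}$. Add edges $su_i$, $u_it_{ij}$ and $u_jt_{ij}$ of capacity 1, and edges $t_{ij}s$ of capacity 2. Raising each $su_i$ to $k-1$ gives a circulation, so the graph is $(k-1)$-balanced.

Let $D^i$ send one unit from $s$ to each $t_{ij}$ with $j\ne i$. It is feasible, by routing through the vertices $u_j$. Every route to $t_{ij}$ uses $su_i$ or $su_j$. Summing the load of $D^i$ on $su_i$ over all $i$ gives $k\rho\ge\binom k2$, so $\rho\ge(k-1)/2$.

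With $k=\lfloor\alpha\rfloor+1$ this gives $\Omega(\alpha)$ for one source, so Theorem 1 is also tight when $\alpha>q$. The demands $D^i$ remain feasible when symmetrized, which gives $\Omega(\sqrt q)$ for symmetric demands. For vertex capacities, delete the edges $t_{ij}s$, ignore directions, and give $s$ capacity $k$ and all other vertices capacity 1. The same count, taken at the vertices $u_i$, gives $\Omega(\sqrt q)$. ∎

### Balance of the demand alone is not enough

One might hope to unify Theorems 1 and 2 by a $\tilde O(\sqrt n)$ bound for *Eulerian demands* in arbitrary digraphs. No such bound holds.

**Proposition 10.** There are digraphs in which every oblivious routing has ratio $\Omega(n^{2/3})$ on Eulerian demands.

*Proof.* Arrange $k^2$ layers of $k$ vertices in a cycle, with all unit-capacity edges from each layer to the next. Add vertices $a,b$ and edges $va$, $ab$, $bv$ of capacity $k^2$, for every layer vertex $v$. Then $n=k^3+2$.

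For a unit edge $uv$, demand $k^2/2$ in each direction is feasible through $ab$. Hence $f_{uv}(uv)\le2\rho/k^2$. Every other $u$–$v$ path uses $ab$ or an edge between the first two layers, and these edges have total capacity $2k^2$. Unit demand on all $k^4$ unit edges is feasible and Eulerian. Therefore $k^4(1-2\rho/k^2)\le2k^2\rho$, which gives $\rho\ge k^2/4$. ∎

Two questions remain open: the exact exponent for Eulerian demands, and the optimal logarithmic factors in Theorems 1 and 2. I have not optimized those factors, and for a single source the bound of [4] has fewer logarithms than Theorem 1.

## References

1. Y. Al-Najjar, W. Ben-Ameur, J. Leguay. Approximability of robust network design: the directed case. STACS 2022.
2. Y. Azar, E. Cohen, A. Fiat, H. Kaplan, H. Räcke. Optimal oblivious routing in polynomial time. *J. Comput. Syst. Sci.* 69 (2004).
3. D. Bertsimas, V. Goyal. On the power and limitations of affine policies in two-stage adaptive optimization. *Math. Program.* 134 (2012).
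4. A. Ene, G. Miller, J. Pachocki, A. Sidford. Routing under balance. STOC 2016; arXiv:1603.09009.
5. M. T. Hajiaghayi, R. Kleinberg, T. Leighton, H. Räcke. Oblivious routing on node-capacitated and directed graphs. SODA 2005; *ACM Trans. Algorithms* 3 (2007).
6. R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM* 56 (2009).
7. T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM* 46 (1999).
8. L. Lovász, P. Winkler. Efficient stopping rules for Markov chains. STOC 1995.
9. M. Pătraşcu, M. Thorup. Planning for fast connectivity updates. FOCS 2007.
10. H. Räcke. Minimizing congestion in general networks. FOCS 2002.
11. H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
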